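\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathsf E}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{Mixing potentials with purely absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded ergodic potential on the line which is mixing of all orders, and whose Schr\"odinger operator almost surely has purely absolutely continuous spectrum. The underlying flow has absolutely continuous spectrum as well. The same is done for Jacobi matrices.
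\end{abstract}

\maketitle

\section{Main results}

In one dimension even weak disorder stops a quantum particle, so conduction is usually read as a sign of long range order. How much order is really needed is a basic question about ergodic operators. Here we show that a medium can conduct throughout its spectrum although all its correlations die out at large distances.

Let $T^t$ be a continuous flow on a compact metric space $X$, with an ergodic probability measure $\mu$ of full support. A continuous function $v:X\to\R$ defines the Schr\"odinger operators
\begin{equation}\label{schro}
H_\omega=-\frac{d^2}{dx^2}+v(T^x\omega),\qquad \omega\in X,
\end{equation}
on $L^2(\R)$. Likewise, a homeomorphism $T$ and two continuous functions $a,b$ define the Jacobi matrices
\begin{equation}\label{jacobi}
(J_\omega u)_x=a(T^x\omega)u_{x+1}+a(T^{x-1}\omega)u_{x-1}+b(T^x\omega)u_x,\qquad x\in\Z.
\end{equation}

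By Kotani's theorem \cite{K}, absolutely continuous spectrum forces the past of the potential to determine its future (see also \cite{R}). Under regularity assumptions on the spectrum as a set, purely absolutely continuous spectrum even forces almost periodicity \cite{SY}. The Kotani--Last conjecture predicted almost periodicity in general. It was disproved by Avila \cite{A}, and further counterexamples were given in \cite{VY,YZ,DY}. Examples arising from Sodin--Yuditskii theory were recently shown to be almost periodic in a generalized sense \cite{DLS}. The results closest to ours are the following.

\begin{Theorem}\label{known}
\begin{enumerate}
\item \cite{A} There are a weakly mixing uniquely ergodic flow and a non-constant $v$ such that every $H_\omega$ has purely absolutely continuous spectrum.
\item \cite{A} There are a weakly mixing uniquely ergodic map and a non-constant $b$ such that, with $a=1$, every $J_\omega$ has some absolutely continuous spectrum.
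\item \cite{VY} There are ergodic Jacobi matrices which have purely absolutely continuous spectrum and are not almost periodic.
\end{enumerate}
\end{Theorem}

Avila \cite[Section 1]{A} raised the question whether some natural condition on the dynamics, stronger than the lack of almost periodicity, prevents absolutely continuous spectrum. Parts (1) and (2) show that weak mixing, proposed by Jitomirskaya, does not. But a weakly mixing potential may still nearly repeat itself along a sequence of distances. The standard conditions that forbid this are mixing, mixing of all orders, and absolute continuity of the dynamical spectrum. We show that even together they are no obstruction.

Recall that $T$ is \emph{mixing of all orders} if
$$\int\prod_{q=0}^l f_q\circ T^{t_q}\,d\mu\longrightarrow\prod_{q=0}^l\int f_q\,d\mu\qquad\text{as }\min_q\,(t_q-t_{q-1})\to\infty,$$
for all $l$ and all bounded $f_q$. It has \emph{absolutely continuous dynamical spectrum} if the unitary group $f\mapsto f\circ T^t$ has purely absolutely continuous spectrum on the orthogonal complement of the constants.

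\begin{Theorem}\label{main}
\begin{enumerate}
\item There exist a flow, which is mixing of all orders and has absolutely continuous dynamical spectrum, and a non-constant continuous $v$, such that $H_\omega$ has purely absolutely continuous spectrum for a.e. $\omega$.
\item There exist a homeomorphism with the same two properties and continuous $a,b$, not both constant and with $a>0$ a.e., such that $J_\omega$ has purely absolutely continuous spectrum for a.e. $\omega$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
\begin{enumerate}
\item The potentials in part (1) are almost surely real analytic. The spectrum consists of $[0,\infty)$, countably many narrow bands in $[-4,-1]$, and a countable set of accumulation points of these bands.
\item We do not know an earlier mixing example, nor an earlier weakly mixing Jacobi matrix with purely absolutely continuous spectrum.
\item Unlike Theorem \ref{known}(1), our result concerns almost every $\omega$, and we do not claim unique ergodicity. The method does not give $a=1$ in part (2). We also leave open whether purely absolutely continuous spectrum is compatible with positive entropy of the potential.
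\end{enumerate}
\end{Remark}

One part of the construction, the inductive choice of the clusters of bands, follows a pattern used in the work of Avila, Jitomirskaya and Zhou \cite{AJZ} on the almost Mathieu operator. They build a frequency in steps. The size of each new large partial quotient follows a prescribed rate. Its position is free, and it is placed so far out that what has been achieved before survives. The Borel--Cantelli lemma then gives almost everywhere convergence of the solvable approximants.

We also proceed in steps, with the frequency vector of a finite gap potential. A narrow band corresponds to a sparse train of solitons, whose density is the frequency, and each soliton displaces all other trains. We add clusters of bands, the $r$-th cluster having frequencies of order $p^{-100}$, $p\ge p_r$. Because of this prescribed rate, for \emph{every} large $t$ many trains of a cluster have period comparable to $t$. The number of their solitons in $[0,t]$ then fluctuates widely, and so does the total displacement. The freedom in $p_r$ is used to make the displacements of the different clusters generate a dense group.

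Some other ingredients are also borrowed. Sliding of nearby orbits is the source of weak mixing in \cite{A}, and mixing by random displacements goes back to Ornstein \cite{O}. Limits of theta functions with many narrow bands, and their reading as soliton gases, appear in \cite{V,EKMV}.

\section{Preliminaries}

Let $\HH=\{\Re\kappa>0\}$, which $E=-\kappa^2$ maps onto $\C\setminus[0,\infty)$. Its Green function and the potential of a signed measure $\sigma$ are
$$G(\kappa,\kappa')=\ln\Big|\frac{\kappa+\overline{\kappa'}}{\kappa-\kappa'}\Big|,\qquad G\sigma=\int G(\cdot,\kappa')\,d\sigma(\kappa').$$
The energy of $\sigma$ is $\mathcal E(\sigma)=\int G\sigma\,d\sigma=\frac1{2\pi}\int_\HH|\nabla G\sigma|^2$.

\subsection{Finite gap operators}
Let $g(x,E)$, $\Im E>0$, be the diagonal Green function of a Schr\"odinger operator or a Jacobi matrix. We call the operator \emph{reflectionless} on an open set $O\subset\R$ if $\arg g(x,E+i0)=\pi/2$ for all $x$ and all $E\in O$.

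Let $I_1,\dots,I_N\subset[1,2]$ be disjoint nondegenerate compact intervals. There are unique signed measures $\sigma_i$ on their union such that $\sigma_i(I_j)=\delta_{ij}$ and $G\sigma_i$ is continuous and constant on each $I_j$. Put
\begin{equation}\label{data}
Q_{ij}=2\,G\sigma_i|_{I_j},\quad U_i=2\int\kappa\,d\sigma_i,\quad \tilde U_i=2\,G\sigma_i(3),\quad P_i=(G\sigma_i)'(3).
\end{equation}
The matrix $Q$ is symmetric and $\langle n,Qn\rangle=2\mathcal E(\sum n_i\sigma_i)$. Define
\begin{equation}\label{theta}
\Theta(z)=\sum_{n\in\Z^N}\exp\Big(\langle n,z\rangle-\frac12\langle n,Qn\rangle\Big),
\end{equation}
$$\E=[0,\infty)\cup\Big\{-\kappa^2:\kappa\in\bigcup I_j\Big\},\qquad \tilde\E=\{0\}\cup\{(E+9)^{-1}:E\in\E\}.$$
We use the Its--Matveev formula and its Jacobi analogue.

\begin{Theorem}[\cite{IM}, {\cite[Chapter 3]{BBEIM}}, {\cite[Chapter 1]{GH}}, {\cite[Chapters 8, 9]{T}}]\label{fg}
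There are real constants $c$, $c_a>0$, $c_b$, depending on the intervals, and absolute constants $C$, $c_*$, such that the following holds for every $z\in\R^N$.
\begin{enumerate}
\item The Schr\"odinger operator with potential
\begin{equation}\label{IM}
V(x)=c-2\,\partial_x^2\ln\Theta(z+xU)
\end{equation}
has spectrum $\E$ and is reflectionless on its interior. Moreover $|V|,|V'|\le C$.
\item The Jacobi matrix with coefficients
\begin{equation}\label{IMJ}
\begin{aligned}
a_x^2&=c_a\frac{\Theta(z+(x+1)\tilde U)\,\Theta(z+(x-1)\tilde U)}{\Theta(z+x\tilde U)^2},\\
b_x&=c_b+c_*\,\partial_s\ln\frac{\Theta(z+x\tilde U+sP)}{\Theta(z+(x-1)\tilde U+sP)}\Big|_{s=0}
\end{aligned}
\end{equation}
has spectrum $\tilde\E$ and is reflectionless on its interior.
\end{enumerate}
\end{Theorem}

Here is the dictionary with the usual notation. The spectral curve is the double of $\HH\setminus\bigcup I_j$. Take $a$-cycles around the $I_j$, and $b$-cycles which join $I_j$ to $\partial\HH$ and return along the mirror image. Then the $2\,\partial(G\sigma_j)$ are the holomorphic differentials with $a$-periods $2\pi i$ and $0$, and $-Q$ is their period matrix. For real $\kappa\to\infty$ we have $G\sigma_j(\kappa)=U_j/\kappa+O(\kappa^{-3})$. In part (2) the two points at infinity are $\kappa=3$ and its mirror image. The version with $a$-cycles around the gaps is related to this one by Poisson summation in \eqref{theta}, which only changes $c,c_a,c_b$. The bounds on $V$ follow from the first two trace formulas, which bound $V$ and $V^2-V''/2$ because all bounded gaps lie in $[-4,0]$.

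\subsection{Narrow bands}
Let $I_i=[\kappa_i-w_i,\kappa_i+w_i]$. Assume that the discs $B_i=\{|\kappa-\kappa_i|<d_i\}$, $d_i\le 1/2$, are disjoint and that $\sum w_i/d_i\le\epsilon_0$, a small absolute constant. For a function $\phi$ which is $C^1$ on each $I_i$, set
$$|\phi|_*=\sum_i w_i\sup_{I_i}|\phi'|.$$
Let $\rho_i$ be the arcsine probability measure of $I_i$. Then
\begin{equation}\label{arcsine}
G\rho_i(\kappa)=\ln\frac2{w_i}+\int\ln(\kappa+\kappa')\,d\rho_i(\kappa'),\qquad\kappa\in I_i,
\end{equation}
and $|(G\rho_i)'|\le C/d_j$ on every $I_j$. Hence $|G\rho_i|_*\le C\epsilon_0$.

\begin{Lemma}\label{narrow}
We have
$$\Big|\int\phi\,d\sigma_i-\phi(\kappa_i)\Big|\le2|\phi|_*,\qquad \langle n,Qn\rangle\ge2\sum_i n_i^2\ln\frac{d_i}{w_i}.$$
\end{Lemma}

\begin{proof}
Extend $\phi-\phi(\kappa_j)$ from $I_j$ to a function supported in $|\kappa-\kappa_j|\le2w_j$ with Lipschitz constant at most $C\sup_{I_j}|\phi'|$. The sum $\psi$ of these extensions satisfies $\|\nabla\psi\|_{L^2}\le C|\phi|_*$. The measure $\tau=\sigma_i-\rho_i$ has mass zero on each $I_j$, so
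$$\Big|\int\phi\,d\tau\Big|=\Big|\int\psi\,d\tau\Big|=\frac1{2\pi}\Big|\int_\HH\nabla\psi\cdot\nabla G\tau\Big|\le C|\phi|_*\,\mathcal E(\tau)^{1/2}.$$
As $G\sigma_i$ is constant on each $I_j$, we have $\mathcal E(\tau)=-\int G\rho_i\,d\tau$. Taking $\phi=G\rho_i$ above gives $\mathcal E(\tau)^{1/2}\le C\epsilon_0$. Thus $|\int\phi\,d\tau|\le|\phi|_*$ for every $\phi$. Since also $|\int\phi\,d\rho_i-\phi(\kappa_i)|\le|\phi|_*$, the first bound follows.

The potential of $\sum n_i\sigma_i$ has flux of modulus $2\pi|n_i|$ through each circle $|\kappa-\kappa_i|=s$, $w_i<s<d_i$. By Cauchy--Schwarz, its Dirichlet integral over this annulus is at least $2\pi n_i^2\ln(d_i/w_i)$. Summing over $i$ gives the second bound.
\end{proof}

\section{Choice of the frequencies}

We first list the properties we want from the limit of the period matrices. Let $\I$ be a countable set, $\Z^{(\I)}$ the group of finitely supported integer vectors, and $e_i$ the coordinate vectors. Let $Q=D+A$ be a real symmetric matrix indexed by $\I$, where $D$ is diagonal with entries $D_i>0$ and $A$ has zero diagonal. Let $\cL$ be the Banach space of real sequences with norm
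$$\|v\|=\sum_i|v_i|/D_i.$$

\begin{Definition}
We call $Q$ \emph{admissible} if there are numbers $\ell_i\ge1$ and vectors $W^r\in\cL$, $r\ge1$, with the following properties.
\begin{enumerate}
\item[(A1)] $\sum_i\ell_i^2D_i^{-1/20}\le1/100$.
\item[(A2)] $|A_{ij}|\le\ell_i$ and $|W_i^r|\le\ell_i$ for all $i,j,r$, and
\begin{equation}\label{lower}
\langle n,Qn\rangle\ge\sum_i(D_i-\ell_i)n_i^2,\qquad n\in\Z^{(\I)}.
\end{equation}
\item[(A3)] For each $r$ and all large $t$ there are at least $t^{1/200}$ indices $j$ with $12t\le D_j\le24t$ and $\|W^r-Ae_j\|\le t^{-9/10}$.
\item[(A4)] The integer combinations of the $W^r$ are dense in $\cL$.
\end{enumerate}
\end{Definition}

The frequency of the $j$-th train will be comparable to $1/D_j$, and $Ae_j$ is the displacement that one of its solitons causes in the other trains. The exponents are not optimized.

\begin{Proposition}\label{construct}
There are disjoint compact intervals $I_i\subset[1,2]$, $i\in\I$, and finite sets $\I_N\uparrow\I$ with the following properties. Let $Q^N,U^N,\tilde U^N,P^N$ be the data \eqref{data} of the family $(I_i)_{i\in\I_N}$.
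\begin{enumerate}
\item The union of the $I_i$ differs from its closure by a countable set.
\item The data converge entrywise to some $Q,U,\tilde U,P$, and $Q$ is admissible.
\item The entries of $U^N$ and $\tilde U^N$ lie in $[1,5]$, and those of $P^N$ are uniformly bounded. For $n$ supported in $\I_N$, \eqref{lower} also holds with $Q^N$ on the left side.
\end{enumerate}
\end{Proposition}

Each step of the construction uses the following approximation.

\begin{Lemma}\label{dense}
Let $1<\beta<2$. The integer combinations of the functions $G(\lambda,\cdot)$, $\beta<\lambda<2$, are dense in $C^1[1,\beta]$.
\end{Lemma}

\begin{proof}
For real $s$, the functions $m\,(G(\lambda+s/m,\kappa)-G(\lambda,\kappa))$ tend to $-2s\kappa/(\lambda^2-\kappa^2)$ as $m\to\infty$. So the closure contains the real span of the functions $\kappa/(\lambda^2-\kappa^2)$, $\beta<\lambda<2$. A continuous functional that annihilates them does so for all $\lambda>\beta$, by analyticity. Expanding at $\lambda=\infty$, it annihilates all odd polynomials. These are dense in $C^1[1,\beta]$.
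\end{proof}

\begin{proof}[Proof of Proposition \ref{construct}]
We will choose points $\lambda_r$ and integers $p_1<p_2<\cdots$, where $\lambda_1=1$ and $p_1$ is a large absolute constant, such that
\begin{equation}\label{spacing}
\lambda_r+2^{1-p_r}<\lambda_{r+1}<2.
\end{equation}
Let $\I=\{(r,p):r\ge1,\ p\ge p_r\}$. We say that $i=(r,p)$ belongs to the cluster $r$ and has level $p(i)=p$, and we put
$$\kappa_i=\lambda_r+2^{-p},\qquad d_i=2^{-p-2},\qquad w_i=e^{-p^{100}},\qquad\ell_i=2p.$$
The discs $B_i$ are disjoint and contain none of the $\lambda_r$. At most $p$ indices have level $p$, so $\sum w_i/d_i^2\le\epsilon_0$. The only points added by taking the closure of $\bigcup I_i$ are the $\lambda_r$ and their limit, which gives (1). For $\kappa\in I_i$ and $\lambda\in[1,2]\setminus B_i$ we have
\begin{equation}\label{green}
0\le G(\lambda,\kappa)\le\ln(8/d_i)\le\tfrac45\,p(i),\qquad|\partial_\kappa G(\lambda,\kappa)|\le3/d_i.
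\end{equation}

\smallskip
\noindent\textbf{The induction.} For a function $\phi$ on the bands, let
$$\mathcal N(\phi)=\sum_i p(i)^{-100}|\phi(\kappa_i)|+|\phi|_*.$$
At the start of step $m\geq 1$, the clusters $r\le r_m$ are fixed (with $r_1=1$), and $\beta=\lambda_{r_m}+2^{1-p_{r_m}}<2$. Pick an index $i_m$ in one of them and $s_m\in\Q$. By the usual bookkeeping we arrange that every pair in $\I\times\Q$ is picked infinitely often.

Take $\psi\in C^1[1,\beta]$ equal to $s_m$ on $I_{i_m}$ and to $0$ outside $B_{i_m}$. Lemma \ref{dense} gives $r_{m+1}>r_m$, points $\beta<\lambda_{r_m+1}<\dots<\lambda_{r_{m+1}}<2$ and integers $c_r$ such that
$$\phi_m=\sum_{r_m<r\le r_{m+1}}c_r\,G(\lambda_r,\cdot)$$
is within $1/m$ of $\psi$ in $C^1[1,\beta]$. The existing bands then contribute at most $1/m$ to $\mathcal N(\phi_m-s_m1_{I_{i_m}})$. By \eqref{green}, all bands yet to be constructed, wherever they are placed subject to \eqref{spacing}, contribute at most
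$$\Big(\sum_{r_m<r\le r_{m+1}}|c_r|\Big)\sum_{p\ge p_{r_m+1}}p\,\big(p^{-99}+3\cdot2^{p+2}e^{-p^{100}}\big).$$
Choose $p_{r_m+1}<\dots<p_{r_{m+1}}$, all larger than $p_{r_m}$, so large that this is at most $1/m$, that \eqref{spacing} holds for the new points, and that the next $\beta$ is less than $2$. Whatever is done later, we have
\begin{equation}\label{robust}
\mathcal N(\phi_m-s_m1_{I_{i_m}})\le2/m.
\end{equation}

\smallskip
\noindent\textbf{The limit.} Let $\mathcal F$ be the linear span of the countably many functions
$$G\rho_j,\quad G(\lambda_r,\cdot),\quad1_{I_j},\quad\kappa,\quad G(3,\cdot),\quad\partial_\lambda G(\lambda,\cdot)|_{\lambda=3}.$$
Each has finite $|\cdot|_*$. By Lemma \ref{narrow} and a diagonal argument, we can choose $\I_N\uparrow\I$ so that $\hat\phi_i=\lim_N\int\phi\,d\sigma_i^N$ exists for all $\phi\in\mathcal F$ and $i\in\I$. Then
\begin{equation}\label{hat}
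|\hat\phi_i-\phi(\kappa_i)|\le2|\phi|_*.
\end{equation}
Since $Q^N_{ij}=2\int G\sigma_i^N\,d\rho_j=2\int G\rho_j\,d\sigma_i^N$, all the data converge. The bounds on $U^N,\tilde U^N,P^N$ follow from Lemma \ref{narrow}, because $2\kappa_i\in[2,4]$ and $2G(3,\kappa_i)\in[2\ln2,2\ln5]$. We set $W^r=2\hat\phi$ with $\phi=G(\lambda_r,\cdot)$.

\smallskip
\noindent\textbf{Admissibility.} By \eqref{arcsine} and \eqref{hat}, $D_i=2p(i)^{100}+O(1)$. Thus the sum in (A1) is at most $\sum_{p\ge p_1}4p^{-2}$, which is small. The entrywise bounds in (A2) follow from \eqref{green} and \eqref{hat}. Since $2\ln(d_i/w_i)\ge D_i-\ell_i$, Lemma \ref{narrow} gives \eqref{lower} for $Q^N$, and hence for $Q$.

For (A3), let $j=(r,p)$ and $\phi=G(\lambda_r,\cdot)-G\rho_j$. The band $I_j$ lies within $2^{1-p}$ of $\lambda_r$. So on $I_i$, $i\ne j$, we have $|\phi|\le C2^{-p}/d_i$ and $|\phi'|\le C2^{-p}/d_i^2$. The band $I_j$ itself contributes at most $Cw_j/d_j$ to $|\phi|_*$. Hence $|\phi|_*\le C2^{-p}$, and
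$$|(W^r-Ae_j)_i|=2|\hat\phi_i|\le C2^{-p/2}\qquad\text{if }p(i)\le p/2.$$
The other entries are at most $2\ell_i$ in modulus. Therefore $\|W^r-Ae_j\|\le Cp^{-97}$. The levels $p$ with $12t\le D_{(r,p)}\le24t$ are of order $t^{1/100}$, and so is their number. This proves (A3).

Finally, \eqref{hat} gives $\|\hat\phi\|\le\mathcal N(\phi)$, and $\hat\phi=e_j$ for $\phi=1_{I_j}$. By \eqref{robust}, the vector $2\hat\phi_m=\sum c_rW^r$ is within $4/m$ of $2s_me_{i_m}$. So the closed group generated by the $W^r$ contains $\Q e_i$ for every $i$, and (A4) follows.
\end{proof}

\section{Mixing}

In this section $Q$ is any admissible matrix and $U$ is any vector with $1\le U_i\le5$. We give a meaning to the linear flow in the direction $U$ on $\R^\I/Q\Z^{(\I)}$, and show that it is mixing. By (A1), $\sum\ell_i/D_i\le1/100$, $D_i\geq 100\ell_i$ and $\ell_i\le D_i^{1/40}$. In particular $U$ and all $Qn$, $n\in\Z^{(\I)}$, belong to $\cL$.

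\subsection{The phase space}
Let $\B=\prod_i[-D_i/2,D_i/2]$. Let $\m$ be the restricted product of the measures $dz_i/D_i$ (see \cite{M} for such measures). This is the $\sigma$-finite measure on $\R^\I$ which is carried by the union of the sets
$$\R^F\times\prod_{i\notin F}[-D_i/2,D_i/2],\qquad F\text{ finite},$$
and equals the product measure on each of them. On $\B$ it is a probability measure with independent uniform coordinates.

\begin{Lemma}\label{trans}
The measure $\m$ is invariant under translation by every $v\in\cL$. If $K\subset\B$ is a convex Borel set, then $\m\{z\in K:z+v\notin K\}\le\|v\|$.
\end{Lemma}

\begin{proof}
Let $\mathcal C$ be a product of bounded intervals, all but finitely many of which are the $[-D_i/2,D_i/2]$. Then
$$\m(\mathcal C+v)=\m(\mathcal C)\lim_{F\uparrow\I}\prod_{i\notin F}(1-|v_i|/D_i)=\m(\mathcal C).$$
So $\m(\cdot+v)$ agrees with $\m$ on the union above, and $\m(\cdot+v)\ge\m$. The same holds for $-v$, which gives equality. Translations are strongly continuous on $L^1(\m)$, as one checks on the indicators of the sets $\mathcal C$.

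A line parallel to $e_i$ meets $K$ in an interval, so the inequality holds for $v=se_i$ by Fubini's theorem. Its left side is subadditive and continuous in $v$, and the general case follows.
\end{proof}

For $z\in\B$ put
$$\delta_i(z)=D_i/2-|z_i|,\qquad M(z)=\sum_i\ell_i^2\,\delta_i(z)^{-1/20}.$$
The function $M$ is convex. By (A1) and Minkowski's inequality, $M\in L^{10}(\B,\m)$. From \eqref{lower} and $D_i-\ell_i\ge2\ell_i\ge2$ we obtain
\begin{equation}\label{expo}
\langle n,z\rangle-\frac12\langle n,Qn\rangle\le\sum_{i:\,n_i\ne0}\Big(\frac{\ell_i}2-\delta_i(z)-(|n_i|-1)^2\Big).
\end{equation}
If $M(z)<\infty$, then $\delta_i\ge\ell_i$ for all but finitely many $i$, and $\sum e^{-\delta_i/2}<\infty$. Hence, for every $R>0$,
\begin{equation}\label{conv}
\sum_{n\in\Z^{(\I)}}e^{\langle n,z\rangle-\frac12\langle n,Qn\rangle+R\sum|n_i|}\le\prod_i\big(1+C_R\,e^{\ell_i/2-\delta_i(z)}\big)<\infty.
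\end{equation}

Consider the convex set
$$\Omega=\Big\{z:\langle n,z\rangle\le\frac12\langle n,Qn\rangle\ \text{ for all }n\in\Z^{(\I)}\Big\}\subset\B.$$
We have $z-Qn\in\Omega$ exactly when $n$ maximizes $\langle n,z\rangle-\frac12\langle n,Qn\rangle$. Almost every $z\in\R^\I$ differs in finitely many coordinates from a point of $\B$ with $M<\infty$. By \eqref{conv} a maximizer then exists, and it is unique outside countably many hyperplanes. So the translates of $\Omega$ by $Q\Z^{(\I)}$ tile $\R^\I$ up to a null set, and $0<\m(\Omega)\le1$.

Write $[z]$ for the representative of $z$ in $\Omega$, and let $\mu$ be the normalized restriction of $\m$ to $\Omega$. The maps $R_vz=[z+v]$ are invertible piecewise translations. By Lemma \ref{trans} they form a $\mu$-preserving action of $\cL$.

By a \emph{test function} we mean a bounded real Lipschitz function of finitely many coordinates. Test functions are dense in the real space $L^2(\mu)$, and Lemma \ref{trans} gives $\|f\circ R_v-f\|_{L^1}\le C_f\|v\|$ for them. So the action is strongly continuous. It is also ergodic. Indeed, if $f$ is invariant, then $z\mapsto f([z])$ is a.e. independent of any finite set of coordinates, and Kolmogorov's zero--one law applies on $\B$.

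\begin{Theorem}\label{mixing}
The flow $T^t=R_{tU}$ on $(\Omega,\mu)$ has absolutely continuous dynamical spectrum and is mixing of all orders.
\end{Theorem}

\subsection{Moving the slow trains}
For $t>1$ let $\Omega_t=\{z\in\Omega:M(z)\le t^{1/10}\}$. This set is convex, and $\m(\Omega\setminus\Omega_t)\le Ct^{-1}$. The first lemma says that a train with no soliton near the origin can be moved freely.

\begin{Lemma}\label{free}
Let $y\in\Omega_t$, and let $y'\in\B$ agree with $y$ outside a finite set $J$. If $\delta_j(y')\ge\ell_j+t^{1/10}$ for all $j\in J$, then $y'\in\Omega$.
\end{Lemma}

\begin{proof}
If $n$ vanishes on $J$, then $\langle n,y'\rangle=\langle n,y\rangle\le\frac12\langle n,Qn\rangle$. Otherwise apply \eqref{expo} to $y'$. The positive terms have $i\notin J$ and $\delta_i<\ell_i$, so their sum is at most $M(y)\le t^{1/10}$. There is at least one term with $i\in J$, and it is at most $-t^{1/10}$.
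\end{proof}

Since $|A_{ij}|\le\ell_j$, the operator $AD^{-1}$ has norm at most $1/100$ on $\ell^\infty$. A Neumann series therefore gives the \emph{frequency vector} $\nu$, with
$$Q\nu=U,\qquad1/2\le D_i\nu_i\le6.$$
Fix $r$ and write $W=W^r$. The second lemma says that each train keeps to its own frequency, up to a small error.

\begin{Lemma}\label{rigid}
Let $z\in\Omega_t$, $0\le s\le t$ and $|b|\le t^{1/10}$. If $n\in\Z^{(\I)}$ and $y=z+sU+bW-Qn\in\Omega$, then
$$|y_i-z_i-D_i(s\nu_i-n_i)|\le C\ell_i\,t^{3/20}\qquad\text{for all }i.$$
\end{Lemma}

\begin{proof}
Let $x=s\nu-n$ and $R=|b|+\sum|x_i|<\infty$. Then $y=z+Qx+bW$, so $|y_i-z_i-D_ix_i|\le\ell_iR$ by (A2). It remains to bound $R$.

As $y,z\in\B$, we always have $|x_i|\le1+\ell_iR/D_i$. If $\delta_i(z)>\ell_i(R+6t)$, then $|y_i+D_in_i|<D_i/2$. This forces $n_i=0$, and so $|x_i|\le6t/\delta_i(z)<1$. In either case
$$|x_i|\le\Big(\frac{\ell_i(R+6t)}{\delta_i(z)}\Big)^{1/20}+\frac{\ell_iR}{D_i}.$$
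Summing, $R\le t^{1/10}+t^{1/10}(R+6t)^{1/20}+R/100$. Hence $R\le Ct^{3/20}$.
\end{proof}

Now fix test functions $f_0,\dots,f_l$. For $0=t_0\le t_1\le\dots\le t_l=t$ and $\mathbf a\in\Z^{l+1}$, put
$$\Phi(\mathbf a)=\int\prod_{q=0}^lf_q([z+t_qU+a_qW])\,d\mu(z).$$
Choose $h$ with $t_h-t_{h-1}\ge t/l$. Let $\mathbf e\in\Z^{l+1}$ have entries $0$ for $q<h$ and $1$ for $q\ge h$, and let $\Delta\Phi(\mathbf a)=\Phi(\mathbf a+\mathbf e)-\Phi(\mathbf a)$.

\begin{Proposition}\label{key}
For every $\mathbf a$ and every integer $L\ge1$ there is $C$, independent of the times $t_q$, such that for large $t$
$$|\Delta^L\Phi(\mathbf a)|\le C\big(t^{-3/4}+t^{-L/400}\big).$$
\end{Proposition}

\begin{proof}
Let $J$ be a set of $k=\lfloor t^{1/200}\rfloor$ indices given by (A3). For $j\in J$ we have $1/48\le t\nu_j\le1/2$ and $\ell_j\le Ct^{1/40}$. For large $t$, the $f_q$ do not depend on the coordinates in $J$.

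We resample these coordinates. Let $z$ have law $\mu$, and let $u$ be independent of $z$ and uniform in $\prod_{j\in J}[-D_j/2,D_j/2]$. Let $\tilde z$ be obtained from $z$ by replacing $z_J=(z_j)_{j\in J}$ with $u$. Put $\xi_{jq}(u)=1$ if $u_j/D_j+t_q\nu_j>1/2$, and $\xi_{jq}(u)=0$ otherwise. Let $\xi_q=\sum_{j\in J}\xi_{jq}$ and $\boldsymbol\xi=(\xi_0,\dots,\xi_l)$.

Call $u$ \emph{clear} if all the numbers $u_j/D_j+t_q\nu_j$ are at distance at least $t^{-4/5}$ from $\pm1/2$. In that case
\begin{equation}\label{clear}
|u_j+D_j(t_q\nu_j-\xi_{jq}(u))|\le D_j/2-12\,t^{1/5}.
\end{equation}
Call $(z,u)$ \emph{good} if
\begin{enumerate}
\item $z\in\Omega_t$, and both $z_J$ and $u$ are clear;
\item $[z+t_qU+bW]\pm k(W-Ae_j)\in\Omega_t$ for both signs, all $q$, all $j\in J$ and all integers $|b|\le2k$.
\end{enumerate}
Each $[z+t_qU+bW]$ has law $\mu$. By Lemma \ref{trans} and (A3), the probability that $(z,u)$ is not good is at most
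$$Ct^{-1}+Ck\,t^{-4/5}+Ck^2\big(t^{-1}+k\,t^{-9/10}\big)\le Ct^{-3/4}.$$

For a good pair, $\tilde z\in\Omega$ by Lemma \ref{free} and \eqref{clear} with $q=0$. On the set where both $z$ and $\tilde z$ lie in $\Omega$, the law of $(z,u)$ is invariant under the exchange of $z_J$ and $u$. Therefore
\begin{equation}\label{swap}
\Phi(\mathbf a)=\mathbb E\prod_qf_q([\tilde z+t_qU+a_qW])+O(t^{-3/4}).
\end{equation}

Let $(z,u)$ be good and fix $q$. Define $n'\in\Z^{(\I)}$, supported in $J$, by $n'_j=\xi_{jq}(u)-\xi_{jq}(z_J)$. Let $b=a_q-\sum n'_j$, so that $|b|\le2k$ for large $t$. Write
$$y=[z+t_qU+bW]=z+t_qU+bW-Qn.$$
By Lemma \ref{rigid}, $y_j=z_j+D_j(t_q\nu_j-n_j)+O(t^{7/40})$ for $j\in J$. Since $|y_j|\le D_j/2$, \eqref{clear} for $z_J$ forces $n_j=\xi_{jq}(z_J)$.

The vector $v=\sum_{j\in J}n'_j(W-Ae_j)$ lies in the convex hull of the $\pm k(W-Ae_j)$. So $y+v\in\Omega_t$ by (2). Set
$$y'=y+v+\sum_{j\in J}(u_j-z_j-D_jn'_j)e_j=\tilde z+t_qU+a_qW-Q(n+n').$$
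As $|v_j|\le2k\ell_j$, we get
$$y'_j=u_j+D_j(t_q\nu_j-\xi_{jq}(u))+O(t^{7/40}),\qquad j\in J.$$
By \eqref{clear} and Lemma \ref{free}, applied to $y+v$, we have $y'\in\Omega$. Thus $y'=[\tilde z+t_qU+a_qW]$ almost surely. Moreover $|f_q(y')-f_q(y)|\le C\|v\|\le Ck\,t^{-9/10}$. Inserting this in \eqref{swap} gives
\begin{equation}\label{smooth}
\Phi(\mathbf a)=\mathbb E\,\Gamma(\mathbf a-\boldsymbol\xi(u))+O(t^{-3/4}),
\end{equation}
where
$$\Gamma(\mathbf c)=\int\prod_qf_q\big([z+t_qU+(c_q+\xi_q(z_J))W]\big)\,d\mu(z)$$
is bounded by $\prod\|f_q\|_\infty$.

The vector $\boldsymbol\xi(u)$ is a sum of $k$ independent vectors. Each equals $0$ with probability $1-t\nu_j\ge1/2$, and equals $\mathbf e$ with probability $(t_h-t_{h-1})\nu_j\ge1/(48l)$. So the law of each is a mixture in which the uniform law on $\{0,\mathbf e\}$ has weight $1/(24l)$. Up to mass $e^{-ck}$, the law of $\boldsymbol\xi(u)$ is then a mixture of convolutions, each having as a factor a symmetric binomial law along $\mathbf e$ with at least $ck$ trials. Split this factor into $L$ binomial laws of comparable size. By unimodality, the first difference of each has $\ell^1$ norm $O(k^{-1/2})$. So the $L$-th difference of the law of $\boldsymbol\xi(u)$ has $\ell^1$ norm $O(k^{-L/2})$. Now apply \eqref{smooth} at $\mathbf a,\mathbf a+\mathbf e,\dots,\mathbf a+L\mathbf e$.
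\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
Let $S_rf=f\circ R_{W^r}$. For a test function $f$, put $\varphi=(S_r-1)^{200}f$. Proposition \ref{key} with $l=1$ and $f_0=f_1=f$ gives
$$\langle\varphi\circ T^t,\varphi\rangle=\Delta^{400}\Phi(0,-200)=O(t^{-3/4}),\qquad t\to+\infty.$$
This function of $t$ is even and bounded, so it is square integrable. Hence the spectral measure of $\varphi$ is absolutely continuous. Since $S_r$ is unitary, such $\varphi$ span a dense subspace of $\ker(S_r-1)^\perp$. Thus a function orthogonal to the absolutely continuous subspace is fixed by every $S_r$. By (A4) and strong continuity it is fixed by all of $\cL$, so it is constant. This proves the first assertion. By the Riemann--Lebesgue lemma, $T$ is mixing.

For mixing of all orders we use induction on the number of factors. Take a sequence of tuples $0=t_0<\dots<t_l$ whose gaps tend to infinity. After passing to a subsequence, the largest gap is $t_h-t_{h-1}$ with $h$ fixed. For bounded real $f_q$ put
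$$F=\prod_{q<h}f_q\circ T^{t_q},\qquad F'=\prod_{q\ge h}f_q\circ T^{t_q}.$$
Consider the set of $v\in\cL$ such that $\int F\,(F'\circ R_v-F')\,d\mu\to0$ for all choices of the $f_q$. It is a subgroup, and it is closed by strong continuity. It contains every $W^r$, by Proposition \ref{key} with $L=1$ and approximation by test functions. By (A4) it is all of $\cL$. In particular, for each fixed $m$,
$$\int FF'\,d\mu=\int FF'_m\,d\mu+o(1),\qquad\text{where }F'_m=\frac1m\sum_{s=1}^mF'\circ T^s.$$
Let $\gamma=\prod_{q\ge h}\int f_q\,d\mu$. By the induction hypothesis, $\int F\,d\mu\to\prod_{q<h}\int f_q\,d\mu$ and
$$\|F'_m-\gamma\|_{L^2}^2\longrightarrow\frac1{m^2}\sum_{s,s'=1}^m\ \prod_{q\ge h}\langle f_q\circ T^s,f_q\circ T^{s'}\rangle-\gamma^2.$$
The right side tends to $0$ as $m\to\infty$, because $T$ is mixing. Hence $\int FF'\,d\mu\to\prod_q\int f_q\,d\mu$.
\end{proof}

\section{Absolutely continuous spectrum}

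It remains to sample the flow by the theta function and to identify the spectral type. We need the following standard fact.

\begin{Lemma}\label{ac}
Let $V^N\to V$ locally uniformly, with $\sup_N\|V^N\|_\infty<\infty$. Suppose that for large $N$ the operators with potentials $V^N$ are reflectionless on an open interval $O$. Then $O$ lies in the spectrum of $H=-d^2/dx^2+V$, and this spectrum is purely absolutely continuous on $O$. The same holds for entrywise limits of uniformly bounded Jacobi matrices.
\end{Lemma}

\begin{proof}
The diagonal Green functions $g^N(x,\cdot)$ converge to $g(x,\cdot)$ in the upper half-plane. Their arguments are Poisson integrals of functions with values in $[0,\pi]$ which equal $\pi/2$ on $O$. This property passes to the limit. By reflection, $\ln g(x,\cdot)$ extends analytically across $O$. So the measure $\varsigma_x$ representing $g(x,\cdot)$ is absolutely continuous on $O$, with positive density. For a bounded Borel set $Z\subset O$ and the indicator $\chi$ of $[-R,R]$,
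$$\operatorname{tr}\big(\chi\,1_Z(H)\,\chi\big)=\int_{-R}^R\varsigma_x(Z)\,dx.$$
Thus $1_Z(H)=0$ exactly when $Z$ is Lebesgue null. For Jacobi matrices, replace the integral by a sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Take the bands and the data of Proposition \ref{construct}, and the flow $T^t=R_{tU}$ on $(\Omega,\mu)$. Let $\Theta^N$ and $\E^N$ belong to the $N$-th finite family. Let $\E$ be the closure of $\bigcup\E^N$, and define $\Theta$ by \eqref{theta} with the sum over $\Z^{(\I)}$.

Let $z\in\Omega$ with $M(z)<\infty$. By Proposition \ref{construct}(3), the bound \eqref{expo} also holds for $Q^N$. The majorant in \eqref{conv} and dominated convergence give
$$\Theta^N(z|_{\I_N}+xU^N)\longrightarrow\Theta(z+xU)$$
locally uniformly in $x\in\C$. For real $x$ all these functions are at least $1$. Let $V^N_z$ be the potentials \eqref{IM}, with constants $c^N$. As the $V^N_z$ are uniformly bounded, so are the $c^N$. Passing to a subsequence, independent of $z$, we have $c^N\to c$ and
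$$V_z^N(x)\longrightarrow V_z(x):=c-2\,\partial_x^2\ln\Theta(z+xU)$$
locally uniformly on $\R$. The limit is real analytic, and $|V_z|,|V_z'|\le C$.

The identity $\Theta(z+Qn)=e^{\langle n,z\rangle+\frac12\langle n,Qn\rangle}\Theta(z)$ shows that $V_{T^tz}(x)=V_z(x+t)$. So the law of $V_z$ is a shift invariant measure on a compact set of functions, in the topology of locally uniform convergence. Let $X$ be its support, with the shift flow and $v(V)=V(0)$. This system is a factor of $(\Omega,\mu,T^t)$. By Theorem \ref{mixing}, it is mixing of all orders and has absolutely continuous dynamical spectrum.

By strong resolvent convergence, the spectrum of $-d^2/dx^2+V_z$ is contained in $\E$. By Lemma \ref{ac} it equals $\E$, and it is purely absolutely continuous on $(0,\infty)$ and in the interior of each band. As $\E$ has gaps, $v$ is not constant.

The rest of $\E$ is a countable set independent of $z$, so it can only carry eigenvalues. A fixed energy is almost surely not an eigenvalue \cite{P}. Indeed, let $\psi_z$ be the normalized eigenfunction, which is unique up to a phase, or $0$ if there is none. The numbers $\int_\Omega\int_m^{m+1}|\psi_z|^2\,dx\,d\mu$ do not depend on $m\in\Z$ and have a finite sum, so they vanish. Thus the spectrum is almost surely purely absolutely continuous.
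\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Theorem \ref{mixing} also applies to $\tilde U$, and both its conclusions pass to the time one map $T=R_{\tilde U}$. As above,
$$\Theta^N(z|_{\I_N}+x\tilde U^N+sP^N)\longrightarrow\Theta(z+x\tilde U+sP)$$
locally uniformly in $(x,s)\in\C^2$. The Jacobi matrices \eqref{IMJ} have norm at most $1/5$, so the constants $c_a^N$ and $c_b^N$ are bounded. Along a subsequence, these matrices converge entrywise to a matrix $J_z$ given by \eqref{IMJ} with the limit data. The transformation rule for $\Theta$ shows that $J_{Tz}$ is the shift of $J_z$. We take for $X$ the support of the law of $J_z$, in the product topology.

By strong convergence and Lemma \ref{ac}, the spectrum of $J_z$ is $\{0\}\cup\{(E+9)^{-1}:E\in\E\}$, and it is purely absolutely continuous outside a fixed countable set. In particular $J_z$ is not diagonal, so $c_a>0$ and all $a_x$ are positive. The coefficients are not constant, since the spectrum is not an interval. The countable set almost surely carries no eigenvalue, as in part (1).
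\end{proof}

\begin{thebibliography}{99}

\bibitem{A} A. Avila, On the Kotani--Last and Schr\"odinger conjectures, J. Amer. Math. Soc. 28 (2015), 579--616.

\bibitem{AJZ} A. Avila, S. Jitomirskaya and Q. Zhou, Second phase transition line, Math. Ann. 370 (2018), 271--285.

\bibitem{BBEIM} E. Belokolos, A. Bobenko, V. Enol'skii, A. Its and V. Matveev, \emph{Algebro-Geometric Approach to Nonlinear Integrable Equations}, Springer, 1994.

\bibitem{DLS} D. Damanik, L. Li and N. Strungaru, Almost periodicity properties arising from the Sodin--Yuditskii theory, arXiv:2610.36403.

\bibitem{DY} D. Damanik and P. Yuditskii, Counterexamples to the Kotani--Last conjecture for continuum Schr\"odinger operators via character-automorphic Hardy spaces, Adv. Math. 293 (2016), 738--781.

\bibitem{EKMV} G. El, A. Krylov, S. Molchanov and S. Venakides, Soliton turbulence as a thermodynamic limit of stochastic soliton lattices, Physica D 152--153 (2001), 653--664.

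\bibitem{GH} F. Gesztesy and H. Holden, \emph{Soliton Equations and Their Algebro-Geometric Solutions}, Vol. I, Cambridge University Press, 2003.

\bibitem{IM} A. Its and V. Matveev, Schr\"odinger operators with finite-gap spectrum and $N$-soliton solutions of the Korteweg--de Vries equation, Theoret. Math. Phys. 23 (1975), 343--355.

\bibitem{K} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in \emph{Stochastic Analysis (Katata/Kyoto, 1982)}, North-Holland, 1984, 225--247.

\bibitem{M} C. C. Moore, Invariant measures on product spaces, in \emph{Proc. Fifth Berkeley Symposium on Mathematical Statistics and Probability}, Vol. II, Part 2, 1967, 447--459.

\bibitem{O} D. Ornstein, On the root problem in ergodic theory, in \emph{Proc. Sixth Berkeley Symposium on Mathematical Statistics and Probability}, Vol. II, 1972, 347--356.

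\bibitem{P} L. Pastur, Spectral properties of disordered systems in the one-body approximation, Comm. Math. Phys. 75 (1980), 179--196.

\bibitem{R} C. Remling, The absolutely continuous spectrum of Jacobi matrices, Ann. of Math. 174 (2011), 125--171.

\bibitem{SY} M. Sodin and P. Yuditskii, Almost periodic Sturm--Liouville operators with Cantor homogeneous spectrum, Comment. Math. Helv. 70 (1995), 639--658.

\bibitem{T} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem{V} S. Venakides, The continuum limit of theta functions, Comm. Pure Appl. Math. 42 (1989), 711--728.

\bibitem{VY} A. Volberg and P. Yuditskii, Kotani--Last problem and Hardy spaces on surfaces of Widom type, Invent. Math. 197 (2014), 683--740.

\bibitem{YZ} J. You and Q. Zhou, Simple counter-examples to Kotani--Last conjecture via reducibility, Int. Math. Res. Not. (2015), no. 19, 9450--9455.

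\end{thebibliography}

\end{document}
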